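\documentclass[letterpaper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}

\title{The Price of Rushing into a Union:\\ Optimal Trade-offs for Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the worst-case trade-off between insertion time $t_u$ and query time $t_q$ for incremental connectivity in the cell-probe model:
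\[ t_q \;=\; n / t_u^{\Theta(t_u)} \;+\; \Theta(\lg n/\lg t_u). \]
The upper bound is deterministic, and the lower bound allows each query to err with probability $1/3$. P\v{a}tra\c{s}cu and Thorup had shown, for data structures that never err, that $t_u=o(\lg n/\lg\lg n)$ implies $t_q\ge n^{1-o(1)}$.

For fully dynamic connectivity we prove $t_q\ge n/2^{O(t_u)}$, with amortization and error $1/3$. This holds on graphs of maximum degree two, where it is optimal. In both problems, constant update time forces linear query time.

The bounds rest on a structure theorem for interleaved products of permutations. It also shows that the bounded-error communication complexity of graph connectivity is $\Theta(n\lg n)$, closing a gap open since the work of Babai, Frankl and Simon in 1986.
\end{abstract}

\section{Introduction}

P\v{a}tra\c{s}cu and Thorup~\cite{PT11} discovered that connectivity queries become almost linear once updates are slightly faster than the time needed to find a root in a union--find forest. We find the whole curve behind this threshold, and show that a constant probability of error does not change it.

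\subsection{Our Results}

A data structure for \emph{incremental connectivity} maintains an undirected graph on $n$ vertices, initially without edges, under insertions of arbitrary edges. A query asks whether two given vertices are connected. In \emph{fully dynamic connectivity}, edges may also be deleted.

Our lower bounds are in the cell-probe model with cells of $w=\Theta(\lg n)$ bits. A data structure has \emph{bounded error} if, in every fixed sequence of operations, each query is answered correctly with probability at least $2/3$. Running times may be expectations over the random coins, and we take all time bounds to be at least $1$. Deterministic and Las Vegas data structures are special cases.

\begin{theorem}\label{thm:inc}
Every bounded-error data structure for incremental connectivity with (non-amortized) insertion time $t_u\ge2$ and query time $t_q$ satisfies
\[ t_q=\Omega\Big(\frac{n}{t_u^{O(t_u)}}+\frac{\lg n}{\lg t_u}\Big). \]
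Conversely, for every integer $2\le t\le n$, there is a deterministic data structure with worst-case insertion time $O(t)$ and worst-case query time $O(n/t^t+\lg n/\lg t)$.
\end{theorem}

The second term is the classical union--find bound. The first term is new, as is the data structure matching it. The proof in~\cite{PT11} loses a factor of $2^{\Theta(\sqrt{t_u\lg n\lg\lg n})}$ in the query time, where we lose only the necessary $2^{\Theta(t_u\lg t_u)}$. For constant $t_u$, for instance, the lower bound rises from $n/2^{O(\sqrt{\lg n\lg\lg n})}$ to $\Omega(n)$. To save a factor of $k$ over linear query time, for $k\le n/\lg n$, insertion time $\Theta(\lg k/\lg\lg k)$ is necessary and sufficient.

With deletions, we obtain a stronger bound that also survives amortization.

\begin{theorem}\label{thm:full}
Every bounded-error data structure for fully dynamic connectivity with amortized update time $t_u$ and amortized query time $t_q$ satisfies $t_q\ge n/2^{O(t_u)}$. This holds even if the graph always has maximum degree two. Conversely, for such graphs and every integer $2\le k\le n$, there is a deterministic data structure with worst-case update time $O(\lg k)$ and worst-case query time $O(n/k+\lg k)$.
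\end{theorem}

Here the proof in~\cite{PT11} gives $t_q\ge n/2^{O(\sqrt{t_u\lg n})}$, without error. We do not match Theorem~\ref{thm:full} on general graphs. For these, the amortized expected update time $O(\lg n(\lg\lg n)^2)$ of Huang et al.~\cite{HHKPT23} is within a factor $O((\lg\lg n)^2)$ of our bound when $\lg n\le t_q\le n^{1-\Omega(1)}$.

\paragraph{The communication complexity of connectivity.}
Both lower bounds come from one two-party game, whose analysis has an independent consequence.

\begin{theorem}\label{thm:cc}
Let the edges of an $n$-vertex graph be divided between two players. With public coins, error $1/3$ and any number of rounds, deciding whether the graph is connected takes $\Theta(n\lg n)$ bits of communication. So does deciding whether two given vertices are connected.
\end{theorem}

\subsection{Lower Bounds}

Fredman and Saks~\cite{FS89} introduced the epoch argument and proved $t_q=\Omega(\lg n/\lg(t_uw))$ for union--find. The denominator was reduced to $\lg t_u$ by Alstrup, Ben-Amram and Rauhe~\cite{ABR99}, and Kaplan, Shafrir and Tarjan~\cite{KST02} handled Boolean queries. For fully dynamic connectivity, P\v{a}tra\c{s}cu and Demaine~\cite{PD06} proved $\max\{t_u,t_q\}=\Omega(\lg n)$, together with trade-offs, for polynomially small error. Alman, Wang and Yu~\cite{AWY18} extended the $\Omega(\lg n)$ bound to constant error. The bounds of \cite{PD06,AWY18} hold for forests, whereas our hard instances contain cycles.

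Query bounds close to $n$ first appeared in~\cite{PT11}. Natarajan Ramamoorthy and Rao~\cite{RR16} simplified the incremental proof; the first version of their report also treats polynomially small error. We know of no earlier improvement to the query bounds of~\cite{PT11}, and of no extension to constant error.

In communication complexity, connectivity has a simple $O(n\lg n)$ protocol: one player sends a spanning forest. Babai, Frankl and Simon~\cite{BFS86} gave a reduction from set disjointness, which yields a randomized lower bound of $\Omega(n)$. Hajnal, Maass and Tur\'an~\cite{HMT88} proved $\Omega(n\lg n)$ for deterministic protocols, and Raz and Spieker~\cite{RS95} proved $\Omega(n\lg\lg n)$ for nondeterministic ones. With bounded error, $\Omega(n\lg n)$ was shown for one round~\cite{SW15} and then for two~\cite{RRV26}. Very recently, Zhang~\cite{Zha26} proved $\Omega(n\lg n)$ for nondeterministic protocols and for polynomially small error, and $\Omega((n/r)\lg n)$ for $r$ rounds with constant error. With constant error and unrestricted rounds, the best bound remained $\Omega(n)$.

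\paragraph{Making one query count.}
The instances of~\cite{PT11} check a coloring with $C$ colors by asking $C$ queries. This extracts $\lg C$ bits per inserted edge, but divides the query bound by $C$. An optimal trade-off calls for $\Omega(\lg n)$ bits per edge from a \emph{single} query. Nondeterministic lower bounds cannot provide this, since both answers to a query have $O(n)$-bit certificates: a cut, or the set of vertices where a path changes owner.

Our query asks whether two points lie on the same cycle of a long product of permutations, whose factors belong alternately to the two players. We show that inside any large rectangle of inputs, the product looks like a mixture of cosets of large products of alternating groups. Such a coset can fix the answer only by favoring permutations that are unusual in some way, for instance by having too many cycles. Hence most rectangles of a cheap protocol leave the answer undecided.

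We borrow several ideas. The epochs and the time tree come from~\cite{FS89,PD06}, and our simulation is an information-theoretic form of the retrieval dictionary argument of~\cite{PT11}. Interleaved products were studied by Gowers and Viola~\cite{GV19}, and Claim~\ref{cl:spread} adapts the Fourier calculation of Derksen and Viola~\cite{DV22}. Conditioning on the first half of one input and the second half of the other, as in Claim~\ref{cl:split}, is a device from XOR lemmas~\cite{BBCR13,Yu22,SY24}. Claim~\ref{cl:group} builds on Bochert's classical argument for finding a 3-cycle~\cite{Boc89}.

\section{Simulation by Communication Games}\label{sec:sim}

Let $G$ be the symmetric group on $[m]$. We write $x^g$ for the image of $x$ under $g$, and multiply from left to right. For $a,b\in G^L$, the \emph{interleaved product} is
\[ a\bullet b=a_1b_1a_2b_2\cdots a_Lb_L. \]
Let $F(g)=1$ if the points $1$ and $2$ lie on the same cycle of $g$, and $F(g)=0$ otherwise. In the \emph{cycle game}, Alice and Bob receive independent uniform $a,b\in G^L$ and must guess $F(a\bullet b)$.

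A \emph{separator} for independent inputs $a,b$ is a finitely valued random variable $Z$ such that $a$ and $b$ remain independent conditioned on $Z$. The transcript of a protocol is an example. We write $\HH$ for entropy and $\II$ for mutual information, and fix $\eps=1/20000$ throughout. The following is proved in Section~\ref{sec:game}.

\begin{theorem}\label{thm:game}
Let $m$ be sufficiently large and $L\ge m^{60}$. Let $Z$ be a separator for the inputs of the cycle game, and let $Y$ be a bit determined by $Z$. Then
\[ \II(a,b;Z)\;\ge\;\eps\,\big(0.47-\Pr[Y\ne F(a\bullet b)]\big)\,Lm\lg m. \]
\end{theorem}

We now extract a separator from a data structure. Addresses have $w$ bits, and both reads and writes count as probes. Starting from a fixed memory state, Alice runs a deterministic cell-probe procedure depending on her input $a$. Bob then runs one depending on his input $b$, on the memory she leaves, and outputs $k$ bits. Let $W_A$ be the set of cells Alice writes and $R_B$ the set of cells Bob probes.

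\begin{lemma}\label{lem:sep}
If $a,b$ are independent, there is a separator $Z$ that determines Bob's output and satisfies
\[ \II(a,b;Z)\le \E\big[(2w+1)|W_A\cap R_B|+|W_A|+|R_B|\big]+k+1. \]
\end{lemma}

\begin{proof}
Let $X$ list the cells of $W_A\cap R_B$, with their contents when Alice finishes, and let $y$ be Bob's output. Assign a bit $r$ to each of the $2^w$ addresses: $0$ on $W_A\setminus R_B$, $1$ on $R_B\setminus W_A$, and an independent fair coin elsewhere. Put $Z=(X,y,r)$.

Each player can test a candidate value $z=(X,y,r)$ alone. Alice accepts if she writes every cell of $X$, leaves the listed contents there, and $r$ is $0$ on all other cells she writes. Bob runs on the initial memory overwritten by $X$, probing some set $R'$. He accepts if he halts with output $y$, has probed every cell of $X$, and $r$ is $1$ on $R'\setminus X$.

Both players accept every value that $Z$ can take on their inputs. Conversely, if both accept, then $R'\setminus X$ is disjoint from $W_A$. Thus Bob's run is the true one, and $X$ and $y$ are the true list and output. It follows that
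\[ \Pr[Z=z\mid a,b]=2^{-2^w}\cdot\Big(\one[\text{Alice accepts}]\,2^{|W_A\setminus X|}\Big)\cdot\Big(\one[\text{Bob accepts}]\,2^{|R'\setminus X|}\Big). \]
The first bracket depends only on $(a,z)$ and the second only on $(b,z)$, so $Z$ is a separator.

A prefix-free encoding gives $\HH(X,y)\le(2w+1)\E|W_A\cap R_B|+1+k$. Also,
\[ \II(a,b;r\mid X,y)\le 2^w-\HH(r\mid a,b)\le\E\big[|W_A|+|R_B|\big]. \]
The lemma follows by the chain rule.
\end{proof}

Our applications use the following combination. We assume from now on that $n$ is large.

\begin{lemma}\label{lem:transfer}
Let $m=\lfloor n^{1/200}\rfloor$ and $L\ge m^{60}$. Suppose the players hold $k$ independent instances $(a^j,b^j)$ of the cycle game. The initial memory and both procedures may depend on shared randomness independent of these instances. If Bob's $j$th output equals $F(a^j\bullet b^j)$ with probability at least $2/3$ for every $j$, then
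\[ \E\Big[|W_A\cap R_B|+\frac{|W_A|+|R_B|}{w}\Big]\;\ge\; c\,kLm, \]
where $c>0$ is a constant depending only on the constants in $w=\Theta(\lg n)$.
\end{lemma}

\begin{proof}
Fix the shared randomness, and let $p$ be the resulting error probability, averaged over $j$. The variable $Z$ of Lemma~\ref{lem:sep} is a separator for each instance. As the instances are independent, Theorem~\ref{thm:game} gives
\[ \II(a,b;Z)\ge\sum_j\II(a^j,b^j;Z)\ge\eps(0.47-p)\,kLm\lg m. \]
Combine this with Lemma~\ref{lem:sep} and average over the shared randomness, using $\E[p]\le1/3$. Finally, divide by $2w+1=\Theta(\lg m)$.
\end{proof}

\section{Lower Bound for Incremental Connectivity}\label{sec:inc}

We may round $t_u$ up to an integer. The main part of Theorem~\ref{thm:inc} is the following.

\begin{theorem}\label{thm:incmain}
There is a constant $C$ such that every bounded-error data structure for incremental connectivity has $t_q\ge n/(Ct_u)^{2Ct_u}$.
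\end{theorem}

Take an integer $C\ge\max\{4,8/c\}$, with $c$ from Lemma~\ref{lem:transfer}, and set $B=h=Ct_u$. If $B^h>\sqrt n$, the theorem follows from $t_q\ge1$. So assume $B^h\le\sqrt n$, which implies $t_u=o(\lg n)$. Define
\[ m=\lfloor n^{1/200}\rfloor,\qquad L=\Big\lfloor\frac{n}{2mB^h}\Big\rfloor\ge m^{60},\qquad M=Lm\ge\frac{n}{4B^h}. \]
It suffices to show $t_q>M$. Suppose for contradiction that $t_q\le M$.

The hard instance follows a complete $B$-ary tree of height $h$. Each node $v$ of the tree owns $M$ vertices $(v,j,x)$ of the graph, for $j\in[L]$ and $x\in[m]$. This uses at most $2B^hM\le n$ vertices.

Edges are inserted in \emph{epochs} $i=h,h-1,\dots,1$. In epoch $i$, for every node $v$ at depth $i$ and every $j\in[L]$, we draw a uniform permutation $\pi_{v,j}\in G$. We insert the edges from $(v,j,x)$ to $(\mathrm{parent}(v),j,x^{\pi_{v,j}})$ for all $x$. Epoch $i$ thus makes $MB^i$ insertions, and all later epochs together make at most $2MB^{i-1}$.

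The instance ends with a \emph{test}. Choose a uniform leaf $\lambda$ and uniform $b_1,\dots,b_L\in G$. For all $j$ and $x$, insert the edge from $(\mathrm{root},j,x)$ to $(\lambda,j+1,x^{b_j})$, where $L+1$ stands for $1$. Then ask whether $(\lambda,1,1)$ is connected to $(\lambda,1,2)$. The test makes at most $Mt_u+t_q\le2Mt_u$ probes in expectation.

Let $a_j$ be the product of the $\pi_{v,j}$ along the path from $\lambda$ up to the root. Before the test, each component within the tree contains exactly one vertex of $\lambda$ and one of the root, and $(\lambda,j,x)$ is connected to $(\mathrm{root},j,x^{a_j})$. Hence the correct answer to the query is $F(a\bullet b)$.

Let $P_i$ be the expected number of cells probed by the test whose last write before the test occurred in epoch $i$.

\begin{lemma}\label{lem:epoch}
For every $i\in\{1,\dots,h\}$, we have $P_i\ge cM/2$.
\end{lemma}

The lemma gives the desired contradiction. Different epochs account for different cells, so the test makes at least $hcM/2\ge4Mt_u$ probes in expectation.

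\paragraph{Proof of Lemma~\ref{lem:epoch}.}
The shared randomness consists of the coins of the data structure, the permutations of all epochs other than $i$, and a uniform leaf $\lambda_v$ below each node $v$ at depth $i$. The initial memory is the state just before epoch $i$.

Alice runs epoch $i$. Bob runs epochs $i-1,\dots,1$. Then, for each of the $k=B^i$ nodes $v$ at depth $i$, he runs a test at the leaf $\lambda_v$ with fresh uniform permutations $b^v$. He undoes the writes of each test before starting the next. Each test therefore ends a legal sequence of operations, and errs with probability at most $1/3$.

The test for $v$ has answer $F(a^v\bullet b^v)$, where $a^v_j$ is $\pi_{v,j}$ multiplied on both sides by permutations fixed by the shared randomness. So the pairs $(a^v,b^v)$ form $k$ independent instances of the cycle game, and the $a^v$ determine Alice's operations.

We have $\E|W_A|\le MB^it_u$ and $\E|R_B|\le2MB^{i-1}t_u+2MB^it_u\le3MB^it_u$. A cell of $W_A\cap R_B$ is either probed in a later epoch, or is last written in epoch $i$ and probed by some test. For uniform $v$, the leaf $\lambda_v$ is uniform, so
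\[ \E|W_A\cap R_B|\le2MB^{i-1}t_u+B^iP_i. \]
Applying Lemma~\ref{lem:transfer} and dividing by $B^i$, we get
\[ cM\le P_i+\frac{2Mt_u}{B}+\frac{4Mt_u}{w}. \]
Each of the last two terms is at most $cM/4$, since $B\ge8t_u/c$ and $t_u=o(w)$. \qed

\paragraph{The logarithmic term.}
It remains to show $t_q=\Omega(\lg n/\lg t_u)$. For $t_u\le\sqrt{\lg n}$, this follows from Theorem~\ref{thm:incmain}. Otherwise $\lg(t_uw)=O(\lg t_u)$, and the argument of Fredman and Saks~\cite{FS89} suffices. We recall it to show that it tolerates error $1/3$.

Use the same epochs with $L=1$, $m=2$, $B=C't_uw$ and $h=\lfloor\log_B(n/4)\rfloor$, for a large constant $C'$. Each $\pi_{v,1}$ is now a random bit. End with a single query between $(\lambda,1,1)$ and $(\mathrm{root},1,1)$, which reveals the parity of the bits on the path. Let $p_i$ be the probability that the query probes a cell last written in epoch $i$.

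With the same shared randomness as above, describe the cells written after epoch $i$, with their final contents. This takes $O(B^{i-1}t_uw)=O(B^i/C')$ bits in expectation. Overwrite the memory from before epoch $i$ with these cells, and run the query for each $\lambda_v$. This guesses the $B^i$ bits of epoch $i$ with average error at most $1/3+p_i$. If $p_i\le0.1$, Fano's inequality requires the description to have $\Omega(B^i)$ bits, which is false for large $C'$. So $t_q\ge\sum_ip_i\ge h/10$. Together with $t_q\ge1$, this gives $t_q=\Omega(\lg n/\lg B)$.

\section{Lower Bound for Dynamic Connectivity}\label{sec:full}

\begin{theorem}\label{thm:fullmain}
Suppose a bounded-error data structure for fully dynamic connectivity on graphs of maximum degree two handles any $U$ updates and $Q$ queries in expected time $Ut_u+Qt_q$. Then $t_u=\Omega(\lg(n/t_q))$.
\end{theorem}

We may assume $t_q\le n/16$. Let $m=\lfloor n^{1/200}\rfloor$. Let $J$ be the largest power of two with $Jm\le n$, and $L_0$ the smallest power of two that is at least $\max\{m^{60},t_q/m\}$. Then
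\[ h:=\lg(J/L_0)\ \ge\ \min\Big\{\lg\frac{n}{4m^{61}},\ \lg\frac{n}{4t_q}\Big\}\ \ge\ \tfrac12\lg(n/t_q). \]

The graph is a ring of $J$ columns, with vertices $(j,x)$ for $j\in\mathbb{Z}_J$ and $x\in[m]$. It is described by permutations $\pi_0,\dots,\pi_{J-1}$, with an edge from $(j,x)$ to $(j+1,x^{\pi_j})$. We first build the ring in which every $\pi_j$ is the identity.

Then come steps $0,\dots,J-1$. In step $i$, let $j$ be the reversal of $i$ as a string of $\lg J$ bits. We replace $\pi_j$ by a uniform permutation, using $m$ deletions followed by $m$ insertions. The last step in each block of $L_0$ steps also asks whether $(0,1)$ is connected to $(0,2)$. The correct answer is $F(\pi_0\cdots\pi_{J-1})$. The expected total time is
\[ T\le3Jmt_u+(J/L_0)t_q\le4Jmt_u. \]

Place the steps, in order, at the leaves of a complete binary tree. For a node $v$, let $W(v)$ and $R(v)$ be the sets of cells written and probed, respectively, during the steps below $v$.

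\begin{lemma}\label{lem:node}
If the left and right children $v_0,v_1$ of a node have $L\ge L_0$ leaves each, then
\[ \E\Big[|W(v_0)\cap R(v_1)|+\frac{|W(v_0)|+|R(v_1)|}{w}\Big]\ge cLm. \]
\end{lemma}

To deduce the theorem, sum over the $h$ levels where the lemma applies. The right-hand sides add up to $hcJm/2$. On the left, charge each cell of $W(v_0)\cap R(v_1)$ to its first probe below $v_1$. The parent of $v_0$ and $v_1$ is the lowest common ancestor of this probe and the preceding write to the cell, so no probe is charged twice. The intersections thus contribute at most $T$. The other terms contribute at most $T/w$ per level, and $h=O(w)$. Hence $T=\Omega(hJm)$, so $t_u=\Omega(h)$.

\paragraph{Proof of Lemma~\ref{lem:node}.}
The shared randomness consists of the coins and the permutations drawn in all other steps. Alice runs the steps below $v_0$. Bob runs those below $v_1$, and outputs the answer to the query in his last step. Every $\pi_j$ is replaced only once, so his deletions do not depend on Alice's input.

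The numbers of these $2L$ steps agree except in their last $\lg(2L)$ bits, and the highest of these bits tells which player runs the step. After reversal, it is the lowest bit that varies. So the replaced permutations, in the order of the ring, belong alternately to Alice and Bob, starting with Alice. Absorb each remaining, fixed permutation into an adjacent random factor. The product at Bob's last query is then $a\bullet b$, for independent uniform $a,b\in G^L$ held by Alice and Bob. Apply Lemma~\ref{lem:transfer} with $k=1$. \qed

\section{Lower Bound for the Cycle Game}\label{sec:game}

In this section $m$ is large, and each $o(1)$ tends to zero with $m$, uniformly in all other parameters. We write $\mu$ for the density of a set in its ambient space, and $\cyc(g)$ for the number of cycles of $g$.

A \emph{rectangle of length $\ell$} is a nonempty set $\cR=\cA\times\cB\subseteq G^\ell\times G^\ell$. Let $\nu_\cR$ be the distribution of $a\bullet b$ for uniform $(a,b)\in\cR$. A rectangle of length $L$ is \emph{large} if $\mu(\cR)\ge m^{-\eps Lm}$.

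A subgroup of $G$ is \emph{wide} if it is a product $N=\prod_K\Alt(K)$ of alternating groups on disjoint sets $K\subseteq[m]$, called \emph{classes}, such that every class has at least $m^{0.9}$ points and at most $m/200$ points are in no class. A \emph{wide coset} is a set $Ng$ with $N$ wide. Any set $uNv=(uNu^{-1})uv$ is also a wide coset. Our structure theorem transfers linear inequalities from wide cosets to large rectangles.

\begin{lemma}\label{lem:structure}
Let $f:G\to[-1,1]$ have average at least $\theta$ on every wide coset. Then $\E_{\nu_\cR}[f]\ge\theta-m^{-2}$ for every large rectangle $\cR$ of length $L\ge m^{60}$.
\end{lemma}

For $\pi\in G$, the \emph{walk} from $x$ is the sequence $x,x^\pi,x^{\pi^2},\dots$ of length $j_0=\lceil m/100\rceil$. Call $\pi$ \emph{regular} if $\cyc(\pi)\le1.5\ln m$ and the walks from $1$ and $2$ together contain $2j_0$ distinct points.

We use the standard fact that the number of cycles of a uniform permutation of $k$ points is a sum of independent indicators with means $1,\frac12,\dots,\frac1k$. By Chebyshev's inequality, it is $(1+o(1))\ln k$ with probability $1-o(1)$. If we reveal the two walks step by step, the first repeated point can only be $1$ or $2$, so a repetition has probability at most $4j_0/(m-2j_0)<0.042$. Thus a uniform permutation is irregular with probability less than $0.05$.

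\begin{lemma}\label{lem:coset}
If $\pi$ is uniform in a wide coset and $y\in\{0,1\}$, then
\[ \Pr[F(\pi)\ne y]+\tfrac12\Pr[\pi\text{ is irregular}]\ge\tfrac12-o(1). \]
\end{lemma}

We first derive Theorem~\ref{thm:game} from the two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Given $Z$, let $\alpha$ be the conditional distribution of $a$. Draw $\tau$ uniformly from $[0,\alpha(a))$, and set $\cA=\{x:\alpha(x)>\tau\}$. Define $\cB$ from $b$ in the same way, with an independent threshold. Conditioned on $(Z,\cA,\cB)$, the pair $(a,b)$ is uniform on $\cA\times\cB$.

Put $\Lambda=\frac12\eps Lm\lg m$. For fixed $Z$, the possible sets $\cA$ are nested. Those of density below $2^{-\Lambda}$ therefore lie in a single set $E$ of density below $2^{-\Lambda}$. Since $a\in\cA$, the probability of drawing one of them is at most
\[ \alpha(E)\le\frac{\KL(\alpha\,\|\,\text{uniform})+1}{\Lambda}, \]
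by the data processing inequality applied to the indicator of $E$. The divergence averages to $\II(a;Z)$, and the same holds for $b$. Since $Z$ is a separator, $I:=\II(a,b;Z)$ equals $\II(a;Z)+\II(b;Z)$. So $\cA\times\cB$ is large except with probability at most $(I+2)/\Lambda$.

Define $f_y(g)=\one[F(g)\ne y]+\frac12\one[g\text{ is irregular}]-\frac12$, which lies in $[-\frac12,1]$. By Lemmas~\ref{lem:coset} and~\ref{lem:structure}, it has average at least $-o(1)$ on every large rectangle. Hence
\[ \E[f_Y(a\bullet b)]\ge-o(1)-\frac{I+2}{2\Lambda}. \]
On the other hand, $a\bullet b$ is uniform in $G$, so the left side is at most $\Pr[Y\ne F(a\bullet b)]-0.475$. Rearranging proves the theorem.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:structure}}

We will cut the product into many independent factors, most of them with high entropy, and then find a prefix that is almost invariant under a wide subgroup. Define $Q(\cR)=\mu(\cR)^{-1/2}\ge1$. The first claim supplies the entropy.

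\begin{claim}\label{cl:spread}
For every rectangle $\cR$ of length $\ell\ge1$ and every $g\in G$, we have $\nu_\cR(g)\le(2e/m)^m\,Q(\cR)^{2/\ell}$.
\end{claim}

\begin{proof}
Replacing $b_\ell$ by $b_\ell g^{-1}$ preserves the density, so assume $g$ is the identity. Write $\cR=\cA\times\cB$ and $Q=Q(\cR)$. Let $\rho$ be an irreducible unitary representation of $G$, with dimension $d$ and character $\chi$. Expanding the trace gives
\[ \chi(a\bullet b)=\sum_{i,j\in[d]^\ell}\phi_{ij}(a)\psi_{ij}(b),\qquad \phi_{ij}(a)=\prod_{k=1}^\ell\rho(a_k)_{i_kj_k},\quad\psi_{ij}(b)=\prod_{k=1}^\ell\rho(b_k)_{j_ki_{k+1}}, \]
where $i_{\ell+1}=i_1$. By Schur orthogonality, the $\phi_{ij}$ are orthogonal under the uniform distribution on $G^\ell$, each with squared norm $d^{-\ell}$. Bessel's inequality gives $\sum_{i,j}|\E[\one_\cA\phi_{ij}]|^2\le d^{-\ell}\mu(\cA)$, and likewise for $\cB$ and the $\psi_{ij}$. By Cauchy--Schwarz,
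\[ |\E_{\nu_\cR}[\chi]|\le\frac{d^{-\ell}\sqrt{\mu(\cA)\mu(\cB)}}{\mu(\cA)\mu(\cB)}=d^{-\ell}Q. \]
We also have $|\chi|\le d$. Comparing $d$ with $Q^{1/(\ell+1)}$ shows that
\[ d\,|\E_{\nu_\cR}[\chi]|\le\min\{d^2,d^{1-\ell}Q\}\le Q^{2/(\ell+1)}. \]
Now $\nu_\cR(1)=\frac1{m!}\sum_\rho d_\rho\E_{\nu_\cR}[\chi_\rho]$. There is one term for each partition of the integer $m$, hence at most $2^m$ terms, and $m!\ge(m/e)^m$.
\end{proof}

The factors of a rectangle can be highly correlated. However, we need independence only as far as translates of $f$ can detect it. For a signed measure $\sigma$ on $G$, define the seminorm
\[ \|\sigma\|=\max_{u,v\in G}\Big|\sum_g\sigma(g)f(ugv)\Big|. \]
Convolution with a probability distribution, on either side, does not increase it.

Set $\delta=m^{-19}$ and $s=m^{41}$. By Hoeffding's inequality and a union bound over $(u,v)$, every distribution on $G$ is within $\delta/2$ of the empirical distribution of some sequence of $q=O(\delta^{-2}\lg|G|)$ elements. There are $|G|^q\le2^s$ such sequences. We can thus partition the distributions on $G$ into at most $2^s$ \emph{types}, each of diameter at most $\delta$. The bound $s$ does not depend on the length of the rectangle, which is what makes the next claim useful.

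\begin{claim}\label{cl:split}
For every rectangle $\cR$ of length $\ell_1+\ell_2$, there is a random pair of rectangles $\cR_1,\cR_2$, of lengths $\ell_1,\ell_2$, such that
\[ \big\|\nu_\cR-\E[\nu_{\cR_1}*\nu_{\cR_2}]\big\|\le2\delta\qquad\text{and}\qquad\E[Q(\cR_1)Q(\cR_2)]\le2^sQ(\cR). \]
\end{claim}

\begin{proof}
Draw $(a,b)$ uniformly from $\cR=\cA\times\cB$. Write $a=(x,a')$ and $b=(b',y)$, where $x,b'\in G^{\ell_1}$ and $a',y\in G^{\ell_2}$. Given $(x,y)$, the parts $a'$ and $b'$ are independent and uniform on the fibers
\[ \cA_x=\{a':(x,a')\in\cA\},\qquad\cB_y=\{b':(b',y)\in\cB\}. \]
Let $\phi_{x,y}$ be the distribution of $x\bullet b'$ for uniform $b'\in\cB_y$. It is defined for all $x\in G^{\ell_1}$ when $\cB_y$ is nonempty. Similarly, let $\psi_{x,y}$ be the distribution of $a'\bullet y$ for uniform $a'\in\cA_x$. Then $\nu_\cR=\E[\phi_{x,y}*\psi_{x,y}]$.

Define
\begin{align*}
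\cA'_{x,y}&=\{x'\in G^{\ell_1}:\phi_{x',y}\text{ has the same type as }\phi_{x,y}\}, & \cR_1&=\cA'_{x,y}\times\cB_y,\\
\cB'_{x,y}&=\{y'\in G^{\ell_2}:\psi_{x,y'}\text{ has the same type as }\psi_{x,y}\}, & \cR_2&=\cA_x\times\cB'_{x,y}.
\end{align*}
The distribution $\nu_{\cR_1}$ is an average of distributions of the same type as $\phi_{x,y}$, so it is within $\delta$ of $\phi_{x,y}$. Likewise, $\nu_{\cR_2}$ is within $\delta$ of $\psi_{x,y}$. This proves the first inequality.

Relative to the uniform distribution on $G^{\ell_1}\times G^{\ell_2}$, the pair $(x,y)$ has density $\mu(\cA_x)\mu(\cB_y)/\mu(\cR)$. Therefore
\[ \E[Q(\cR_1)Q(\cR_2)]=\frac1{\mu(\cR)}\;\mathop{\E}_{x,y\text{ uniform}}\sqrt{\frac{\mu(\cB_y)}{\mu(\cA'_{x,y})}\cdot\frac{\mu(\cA_x)}{\mu(\cB'_{x,y})}}, \]
where a fraction with an empty fiber in the numerator is read as zero. For fixed $y$ with $\cB_y$ nonempty, the sets $\cA'_{x,y}$ partition $G^{\ell_1}$ into at most $2^s$ parts, so $1/\mu(\cA'_{x,y})$ has average at most $2^s$ over $x$. The first fraction thus has average at most $2^s\mu(\cB)$. Symmetrically, the second has average at most $2^s\mu(\cA)$. Cauchy--Schwarz gives the second inequality.
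\end{proof}

The last ingredient concerns only the symmetric group. For $T\subseteq G$, let $T^k$ be the set of products of $k$ elements of $T$.

\begin{claim}\label{cl:group}
If $S\subseteq G$ and $|S|\ge m^{(1-9\eps)m}$, then $(SS^{-1})^{3m^4}$ contains a wide subgroup.
\end{claim}

\begin{proof}
The set $T=SS^{-1}$ contains the identity and is closed under inversion. Translating $S$ on the right leaves $T$ unchanged, so assume $1\in S$. Then $S\subseteq T$. Let $\Gamma$ be the group generated by $T$, and let $\cC$ be the set of all $\Gamma$-conjugates of 3-cycles in $T^4$. There are fewer than $m^3$ 3-cycles, so each member of $\cC$ is reached from one in $T^4$ by at most $m^3$ conjugations by elements of $T$. Hence $\cC\subseteq T^{2m^3+4}$.

A group generated by 3-cycles is the product of the alternating groups on its nontrivial orbits. Apply this to $\langle\cC\rangle$. This group is normal in $\Gamma$, so $\Gamma$ permutes its orbits. Take as classes the orbits of size at least $m^{0.9}$, and let $N$ be the product of their alternating groups. All 3-cycles on a class $K$ are conjugate in $\Alt(K)\subseteq\Gamma$, so all belong to $\cC$. Each element of $N$ is a product of at most $m$ of these 3-cycles. Thus $N\subseteq T^{3m^4}$.

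It remains to count the points in no class. Let $U$ be the set of fixed points of $\langle\cC\rangle$, and $V$ the union of its nontrivial orbits of size below $m^{0.9}$. An element of $\Gamma$ maps an orbit of size $k$ onto another such orbit, in at most $m\cdot k!$ ways. For $3\le k<m^{0.9}$, this is at most $m^{0.9k}$. Indeed, if $k\ge\lg m$, use $m\le2^k$ and $k!\le(k/2)^k$; otherwise use $m\le m^{k/3}$ and $k!\le m^{k/2}$. So the elements of $S$ have at most $m^{0.9|V|}\cdot m^{m-|U|-|V|}$ different restrictions to $[m]\setminus U$.

Let $\Phi\subseteq S$ consist of the elements with one given restriction. Call $\Delta\subseteq U$ a \emph{base} if distinct elements of $\Phi$ differ on $\Delta$, and choose a base $\Delta$ of minimum size. Suppose $|\Delta|>|U|/2$. Then $U\setminus\Delta$ is not a base, so some $g\in\Phi\Phi^{-1}$ other than the identity moves only points of $\Delta$. Let $x$ be one of the points it moves. Since $\Delta\setminus\{x\}$ is not a base, some $g'\in\Phi\Phi^{-1}$ other than the identity fixes $\Delta\setminus\{x\}$ pointwise. It moves $x$, because $\Delta$ is a base. The supports of $g$ and $g'$ meet exactly in $x$, so their commutator is a 3-cycle. This 3-cycle lies in $T^4$ and is supported on $U$, contradicting the definition of $U$.

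Hence $|\Phi|\le m^{|\Delta|}\le m^{|U|/2}$, and altogether $|S|\le m^{m-0.1|V|-0.5|U|}$. It follows that $|U|+|V|\le90\eps m<m/200$, so $N$ is wide.
\end{proof}

We now prove the lemma. Let $r=m^{16}$, and divide the length $L$ into $r$ blocks, each of length at least $L/(2r)$. Applying Claim~\ref{cl:split} to split off one block at a time, we obtain random rectangles $\cR_1,\dots,\cR_r$ with
\begin{equation}\label{eq:blocks}
\big\|\nu_\cR-\E[\nu_{\cR_1}*\cdots*\nu_{\cR_r}]\big\|\le2r\delta=2m^{-3},\qquad\E\Big[\prod_jQ(\cR_j)\Big]\le2^{sr}Q(\cR).
\end{equation}
By Markov's inequality, with probability at least $1-m^{-3}$,
\[ \sum_j\lg Q(\cR_j)\le\tfrac12\eps Lm\lg m+m^{57}+3\lg m\le\eps Lm\lg m. \]
Fix such an outcome. At least half the indices $j$ satisfy $\lg Q(\cR_j)\le(2\eps Lm\lg m)/r$; call them \emph{good}. For good $j$, Claim~\ref{cl:spread} gives
\begin{equation}\label{eq:flat}
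\max_g\nu_{\cR_j}(g)\le(2e/m)^m\,m^{8\eps m}\le\tfrac12\,m^{-(1-9\eps)m}.
\end{equation}

Draw $g_j$ from $\nu_{\cR_j}$ independently, and put $X_j=g_1\cdots g_j$. For this step, measure entropy in nats. The increments
\[ \HH(X_j)-\HH(X_{j-1})=\II(X_j;g_j)=\mathop{\E}_{g\sim\nu_{\cR_j}}\KL(X_{j-1}g\,\|\,X_j) \]
are nonnegative and sum to at most $\ln|G|\le m^2/2$. So some good $j$ has increment at most $m^2/r$. Let $S$ be the set of $g$ with $\KL(X_{j-1}g\,\|\,X_j)\le2m^2/r$. Then $\nu_{\cR_j}(S)\ge1/2$, so $|S|\ge m^{(1-9\eps)m}$ by~\eqref{eq:flat}.

By Pinsker's inequality, $X_{j-1}g$ is within total variation distance $m^{-7}$ of $X_j$ for every $g\in S$. Right multiplication by an element of $SS^{-1}$ therefore moves the distribution of $X_{j-1}$ by at most $2m^{-7}$. By Claim~\ref{cl:group} and the triangle inequality, there is a wide subgroup $N$ each of whose elements moves it by at most $6m^{-3}$.

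Consequently, $X_r$ is within distance $6m^{-3}$ of $X_{j-1}\,\eta\,g_j\cdots g_r$, where $\eta$ is independent and uniform in $N$. The latter is a mixture of uniform distributions on wide cosets, so $\E[f(X_r)]\ge\theta-12m^{-3}$. The excluded outcomes cost at most $2m^{-3}$, and so does the approximation in~\eqref{eq:blocks}. Thus $\E_{\nu_\cR}[f]\ge\theta-16m^{-3}\ge\theta-m^{-2}$. \qed

\subsection{Proof of Lemma~\ref{lem:coset}}

Write $\pi=(\prod_K\eta_K)\,g$, where $g$ is fixed and the $\eta_K\in\Alt(K)$ are independent and uniform. For a class $K$ and a point $z$, let $e_K(z)$ be the first point of $K$ in the sequence $z,z^\pi,z^{\pi^2},\dots$, if there is one. The map $e_K$ does not depend on $\eta_K$, since $\eta_K$ affects only the images of points in $K$.

Let $\pi_K$ be the first-return permutation of $K$, which maps $x$ to $e_K(x^\pi)$. Its cycles correspond to the cycles of $\pi$ that meet $K$. Once the other factors are fixed, $\pi_K$ is $\eta_K$ times a fixed permutation, so it is uniform on a coset of $\Alt(K)$. In particular, every event is at most twice as likely for $\pi_K$ as for a uniform permutation of $K$. We need two consequences.
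\begin{enumerate}
\item[(i)] With probability $1-o(1)$, more than $0.85\ln m$ cycles of $\pi$ meet $K$. This follows from $|K|\ge m^{0.9}$ and the concentration of the number of cycles.
\item[(ii)] Given the other factors, any two distinct points of $K$ share a cycle of $\pi_K$ with probability $\frac12\pm o(1)$. To see this, start at one of them and follow a uniform permutation until it reaches either point. The two outcomes are equally likely, and more than $|K|-2$ steps are needed only with probability $2/(|K|(|K|-1))$. The first $|K|-2$ steps have the same distribution for $\pi_K$, because $\Alt(K)$ is $(|K|-2)$-transitive.
\end{enumerate}

Fix any class $K$. The key point is that a walk can reliably avoid $K$ only if few cycles meet both $K$ and some other class. The two classes then produce almost twice the usual number of cycles.

\begin{claim}\label{cl:avoid}
For $x\in\{1,2\}$, let $E$ be the event that $\pi$ is regular and the walk from $x$ avoids $K$. Then $\Pr[E]=o(1)$.
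\end{claim}

\begin{proof}
Call a class $K'$ \emph{heavy} if the walk contains at least $|K'|/400$ of its points. Under $E$, the walk contains at least $m/200$ distinct points of classes other than $K$. The heavy classes then have total size at least $m/400$. Therefore
\[ \Pr[E]\le\frac{400}{m}\sum_{K'\ne K}|K'|\cdot\Pr[E\text{ and }K'\text{ is heavy}], \]
and it suffices to show that each probability on the right is $o(1)$.

Fix $K'\ne K$. \emph{Mark} the points of $K'$ that equal $e_{K'}(z)$ for some $z\in K$. The marks do not depend on $\eta_{K'}$. Every cycle meeting both $K$ and $K'$ contains a marked point.

Suppose at most $0.2\ln m$ points are marked. If the event in~(i) holds for both classes, then $\cyc(\pi)>(0.85+0.85-0.2)\ln m=1.5\ln m$, and $\pi$ is irregular. So this case contributes $o(1)$.

Otherwise, condition on all factors except $\eta_{K'}$, with more than $0.2\ln m$ points marked. This fixes $x_0=e_{K'}(x)$; if it is undefined, $K'$ is not heavy. Let $x_{i+1}$ be the image of $x_i$ under $\pi_{K'}$, and put $q=\lceil|K'|/400\rceil-1$. If $E$ holds and $K'$ is heavy, then $x_0,\dots,x_q$ are distinct points of the walk. Moreover, $x_1,\dots,x_q$ are unmarked, since a mark on $x_i$ would place a point of $K$ between $x_{i-1}$ and $x_i$.

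For a uniform permutation of $K'$, as long as these conditions have held, the next point is uniform in a subset of $K'$ containing all marked points. Allowing a factor of two for the coset, the probability is at most $2(1-0.2\ln m/|K'|)^q=o(1)$.
\end{proof}

Let $D$ be the event that $e_K(1)$ and $e_K(2)$ are defined and distinct. It holds whenever $\pi$ is regular and both walks meet $K$. By the claim, $\Pr[D]\ge1-\Pr[\pi\text{ is irregular}]-o(1)$.

The event $D$ and the two points are determined by the factors other than $\eta_K$. Under $D$, we have $F(\pi)=1$ exactly when the two points share a cycle of $\pi_K$. By~(ii), $\Pr[F(\pi)\ne y]\ge(\frac12-o(1))\Pr[D]$, and the lemma follows. \qed

\subsection{Proof of Theorem~\ref{thm:cc}}

The upper bound is the spanning forest protocol. For the lower bounds, set $m=\lfloor n^{1/200}\rfloor$ and $L=\lfloor n/(2m)\rfloor$. Form a ring of $2L$ columns as in Section~\ref{sec:full}, with permutations $a_1,b_1,\dots,a_L,b_L$, and attach any leftover vertices to $(0,1)$. The components of the graph correspond to the cycles of $a\bullet b$.

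A protocol deciding whether $(0,1)$ and $(0,2)$ are connected solves the cycle game. Fix its coins so that it errs on at most a third of the inputs. Its transcript, including the answer, is a separator. By Theorem~\ref{thm:game}, the transcript has $\Omega(Lm\lg m)=\Omega(n\lg n)$ bits.

For connectivity of the whole graph, we apply Lemma~\ref{lem:structure} to
\[ f(g)=\frac{\one[\cyc(g)=3]}{0.4\ln^2m}-\one[\cyc(g)=1]. \]
Among the permutations of $k$ points, $(k-1)!$ have one cycle and $\kappa_k(k-1)!$ have three, where
\[ \kappa_k=\sum_{1\le i<j<k}\frac1{ij}=\big(\tfrac12+o(1)\big)\ln^2k. \]
All these permutations have the same sign.

In a wide coset, pick a class $K$ and fix all factors but $\eta_K$. If some cycle avoids $K$, then $\cyc(\pi)\ge2$ and $f\ge0$ for every choice of $\eta_K$. Otherwise $\cyc(\pi)=\cyc(\pi_K)$. The coset containing $\pi_K$ includes either all permutations of $K$ with one or three cycles, or none. Since $\kappa_{|K|}\ge0.4\ln^2m$, the average of $f$ is again nonnegative. So $f$ has average at least $-m^{-2}$ on every large rectangle.

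Suppose a protocol uses at most $\frac12\eps Lm\lg m$ bits. For each setting of the coins, it partitions the inputs into at most $m^{\eps Lm/2}$ rectangles. Those that are not large have total density at most $m^{-2}$. Hence, on uniform inputs,
\[ \E\big[f(a\bullet b)\cdot\one[\text{the protocol says ``connected''}]\big]\ge-2m^{-2}. \]
But if the error is at most $1/3$ on every input, this expectation is at most
\[ \frac13\cdot\frac{\kappa_m}{0.4\,m\ln^2m}-\frac2{3m}=-\frac{1/4-o(1)}{m}, \]
a contradiction. \qed

\section{Matching Upper Bounds}

Both data structures keep fast search trees only for pieces of the graph, and let a query traverse the graph of pieces. This is in the spirit of clustering~\cite{Fre85} and sparsification~\cite{EGIN97}. Each starts from a memory initialized for the empty graph.

\subsection{The data structure for incremental connectivity}

We use Blum's union--find trees~\cite{Blu86} with degree parameter $t$. They represent a set of size $s$ by a tree of height $O(1+\log_ts)$ with parent pointers. Given their roots, two sets can be united in worst-case time $O(t+\text{height})$. We store the size of each set at its root.

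A set is \emph{small} if it has fewer than $t^t$ vertices, and \emph{big} otherwise. To insert an edge, find the roots of its endpoints. If they differ, there are three cases.
\begin{itemize}
\item If both sets are small, unite them. If the result is big, give it the next unused serial number.
\item If exactly one is small, make its root point to the root of the big set.
\item If both are big, append their pair of serial numbers to a log, and leave the sets separate.
\end{itemize}
A set has fewer than $2t^t$ vertices when it first becomes big, and its root never changes afterwards. So finding a root takes time $O(\min\{t,\lg n/\lg t\})$, and an insertion takes time $O(t)$. Each small set is a whole component. There are at most $k=\lfloor n/t^t\rfloor$ big sets, and the log describes the connectivity among them.

We keep the log at size $O(k)$ by rebuilding it in the background. It consists of a forest on $[k]$, a frozen batch of at most $k$ pairs, and a current batch. While the current batch grows to $k$ pairs, we spend $O(1)$ time per pair on a graph search, which computes a spanning forest of the old forest and the frozen batch. When the current batch is full, the new forest replaces those two parts, and the current batch is frozen.

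A query finds the two roots. If both sets are big, it searches the log in time $O(k)$; otherwise it compares the roots. The total is $O(n/t^t+\lg n/\lg t)$, which completes the proof of Theorem~\ref{thm:inc}.

\subsection{The data structure for maximum degree two}

Every component is a path or a cycle. We partition it into subpaths, called \emph{pieces}, of at most $k^2$ vertices. Each piece is stored in a balanced tree that supports splitting, concatenation, reversal, and finding the size and the ends, in worst-case time $O(\lg k)$. The remaining edges are stored at their endpoints. We maintain the invariant that two distinct pieces joined by an edge have more than $k^2$ vertices in total.

An insertion can violate the invariant only at the new edge. A deletion splits at most one piece, and can violate the invariant only at the two edges leaving its old ends. We repair a violation by concatenating the two pieces, which creates no new violation. An update thus takes time $O(\lg k)$.

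By the invariant, a component has $O(1+n/k^2)$ pieces. A query traverses those of one vertex's component, looking for the piece of the other vertex. This takes time $O((1+n/k^2)\lg k)=O(n/k+\lg k)$, which completes the proof of Theorem~\ref{thm:full}.

\end{document}
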